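\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\begin{document}

\begin{center}
{\Large\bf On The Hecke Rank Of Rankin--Cohen Brackets\\[1mm]
And Central Triple Product Values}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ and $g$ be fixed newforms of arbitrary level and character and
of weight at least $2$, without complex multiplication, which are equal
or not twists of each other. We first bound the number of Rankin--Cohen
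brackets $[f,g]_\nu$ in which fewer than $r$ newforms occur. Every dyadic
range of $\nu$ contains $O(r^2)$ of them, apart from the brackets which
vanish by symmetry. We then deduce that in almost every weight $w$ the
central value of the triple product L-function of $f$, $g$ and $h$ is
non-zero for $\gg\sqrt w$ newforms $h$. Up to weight $K$ this gives
$\gg K^{3/2}$ non-zero values. The proof is $2$-adic and uses no moments
of L-functions.
\end{abstract}

\section*{Introduction}

Rankin \cite{Ra56} and Cohen \cite{Co75} attached to two modular forms
$f$ and $g$ of weights $k$ and $l$ the brackets
\begin{equation}\label{bracket}
[f,g]_\nu=\sum_{i=0}^{\nu}(-1)^{\nu-i}\binom{\nu+k-1}{i}
\binom{\nu+l-1}{\nu-i}\,\theta^{\nu-i}f\cdot\theta^{i}g,
\qquad \theta=q\frac{d}{dq}.
\end{equation}
These are modular forms of weight $w=k+l+2\nu$. Up to a constant and
derivatives of lower terms, they are the Taylor coefficients of
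$f(\tau+z)g(\tau-z)$ along the diagonal $z=0$. Suppose that $f$ and $g$
are cuspidal newforms. If a newform $h$ occurs in $[f,g]_\nu$, then
$L(\frac12,f\times g\times\bar h)\neq0$ by a theorem of Harris and Kudla
\cite{HK04}.

We study the following problem. Fix $f$ and $g$. Does the number of
newforms $h$ of weight $w$ and bounded level with non-zero central value
grow at least like a power of $w$?

The family has about $w$ members, whereas the conductor is about $w^8$.
In level one, Blomer, Jana and Nelson \cite{BJN23} proved the Weyl bound
$O(w^{4/3+\varepsilon})$ for the central value. Together with a first
moment of the expected size, this yields $K^{2/3-\varepsilon}$ non-zero
values in all weights up to $K$ together. That is less than the one value
per weight supplied by a non-zero bracket. For the level aspect, with two
of the forms varying, see Feigon and Whitehouse \cite{FW10} and Guan
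\cite{Gu21}. On the algebraic side, Lanphier and Takloo-Bighash
\cite{LT04} determined when a bracket of level one eigenforms is an
eigenform. Recently Takloo-Bighash \cite{Ta26} used brackets of
Eisenstein series to find non-zero central values for $GL(2)$. We know of
no published lower bound by a power of $w$ for a general pair of cusp
forms.

We prove such a bound for almost all weights. Throughout the paper,
\[
f=\sum_{n\ge1}a(n)q^n\qquad\text{and}\qquad g=\sum_{n\ge1}b(n)q^n
\]
are normalized cuspidal newforms of weights $k\ge l\ge2$ without complex
multiplication. If $k=l$, we assume that either $f=g$, or $g$ is not a
twist of $f$ by a Dirichlet character. Let $N$ be the least common
multiple of the levels, and $\chi$ the product of the characters. Since
$[f,f]_\nu=0$ for odd $\nu$, we call an integer $\nu\ge0$
\emph{admissible} if $f\ne g$ or $\nu$ is even.

The space $S_w(N,\chi)$ is the orthogonal sum of subspaces $S(h)$, one
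for each newform $h$ of level dividing $N$, where $S(h)$ is spanned by
the forms $h(d\tau)$ of level $N$. The \emph{Hecke rank} $R(\nu)$ is the
number of $h$ such that $[f,g]_\nu$ has a non-zero component in $S(h)$.
Let $\log^*y$ be the number of times $\log_2$ has to be applied to $y$
to reach a value at most $1$.

\begin{Thm}\label{main}
For all integers $r\ge1$ and all $K\ge1$ we have
\[
\#\{\nu\le K\text{ admissible}:\ R(\nu)<r\}\ \ll_{f,g}\
r^2\bigl(1+\log^*(K/r^2)\bigr).
\]
The number of such $\nu$ with $K<\nu\le 2K$ is $O_{f,g}(r^2)$.
\end{Thm}

Our second result is the application to central values. Let $V(w)$ be
the number of newforms $h$ of weight $w$, level dividing $N$ and
character $\chi$ with $L(\frac12,f\times g\times\bar h)\ne0$.

\begin{Thm}\label{values}
For every $\varepsilon>0$ there is $c=c(f,g,\varepsilon)>0$ such that,
for all large $K$,
\[
V(k+l+2\nu)\ \ge\ c\sqrt K
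\]
for all but at most $\varepsilon K$ admissible $\nu\le K$. In particular
\[
\sum_{w\le K}V(w)\ \gg_{f,g}\ K^{3/2}.
\]
\end{Thm}

For example, $f$ and $g$ may belong to any two elliptic curves over $\Q$
without complex multiplication which are not isogenous over
$\overline\Q$. To obtain $K^{3/2}$ from a first moment and a pointwise
bound, one would have to lower the Weyl exponent $4/3$ to $1/2$. One
expects a positive proportion of non-zero values, that is $\gg K^2$. We
do not prove this, nor do we exclude exceptional weights.

The proof has three steps. The coefficients of the Hecke translates of
$[f,g]_\nu$ are approximated by a matrix $M(s)$ which is $2$-adically
analytic in $s=\nu$. At $s=1-k$ an Eichler integral appears. Its
denominator at one large prime exhibits a large non-zero minor. Finally,
many brackets of small rank would make this minor too small $2$-adically
for its height.

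The interpolation is the one behind the triple product $p$-adic
L-functions of Harris and Tilouine \cite{HT01} and of Andreatta and
Iovita \cite{AI21}. Evaluation at negative powers of $\theta$ is central
to the work of Darmon and Rotger \cite{DR14}. We need both only for
$q$-expansions and give direct proofs. The last step follows the pattern
of Laurent's interpolation determinants \cite{La91}.

\subsection*{Notation}
Implied constants may depend on $f$ and $g$. L-functions are normalized
to have centre $\frac12$, and $\bar h$ is the newform with the complex
conjugate coefficients. We put
\[
\kappa=k+l-2,\qquad s_0=1-k,\qquad [x]_j=x(x-1)\cdots(x-j+1).
\]
The $a(n)$, the $b(n)$ and the values of $\chi$ are integers of a number
field $E$. We fix an embedding of $E$ into $\C_2$ and normalize
$|2|_2=\frac12$. For odd $t$ we write $t=\omega(t)\langle t\rangle$ with
$\omega(t)=\pm1$ and $\langle t\rangle\equiv1\pmod4$. By Deligne
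\cite{De74}, for a prime $p$ all conjugates of $a(p)$ have absolute value
at most $2p^{(k-1)/2}$, and similarly for $b(p)$.

\section{Interpolation Of The Brackets}

Let $\cA$ be the ring of power series $\phi=\sum\alpha_is^i$ over $\C_2$
with $|\alpha_i|_2\,2^{i/2}\to0$. The norm
$\|\phi\|=\max_i|\alpha_i|_2\,2^{i/2}$ is multiplicative. For $u\in\Z$ we
have $|\phi(u)|_2\le\|\phi\|$ and $\|s-u\|=2^{1/2}$, and $s-u$ divides
$\phi-\phi(u)$ in $\cA$. The element $2s+u$ is a unit of norm $1$ if $u$
is odd, and it has norm $2^{-1/2}$ if $u$ is even. For odd $t$ we have
$\|s\log\langle t\rangle\|\le2^{-3/2}$. Since $|i!|_2\ge2^{-i}$, the
series $\langle t\rangle^s=\exp(s\log\langle t\rangle)$ lies in $\cA$ and
has norm $1$.

\begin{Def}
Put $\Pi(s)=\prod_{1\le u\le\kappa/2}(2s+2u)$ if $k>l$, and $\Pi(s)=1$ if
$k=l$. For $j\ge0$ we define the rational function
\[
\gamma_j(s)=\Pi(s)\,\frac{[s+k-1]_j\,[s]_j}{j!\,[2s+\kappa]_j}.
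\]
The normalized bracket is
\[
G_\nu=(-1)^\nu\,\Pi(\nu)\binom{2\nu+\kappa}{\nu}^{-1}[f,g]_\nu
=\sum_nG_\nu(n)q^n .
\]
\end{Def}

\begin{Lem}\label{coeff}
We have
\[
G_\nu(n)=\sum_{0<t<n}a(t)b(n-t)\sum_{j=0}^{\nu}
\gamma_j(\nu)(-n)^jt^{\nu-j}.
\]
\end{Lem}

\begin{proof}
In the $n$-th coefficient of (\ref{bracket}), the product $a(t)b(n-t)$
has the factor
\[
\sum_i(-1)^{\nu-i}\binom{\nu+k-1}{i}\binom{\nu+l-1}{\nu-i}
t^{\nu-i}(n-t)^i .
\]
By Vandermonde's identity, the coefficient of $n^jt^{\nu-j}$ in this
polynomial is $(-1)^{\nu-j}$ times
\[
\binom{\nu+k-1}{j}\sum_i\binom{\nu+k-1-j}{i-j}\binom{\nu+l-1}{\nu-i}
=\binom{\nu+k-1}{j}\binom{2\nu+\kappa-j}{\nu-j}.
\]
The last binomial coefficient equals
$\binom{2\nu+\kappa}{\nu}[\nu]_j/[2\nu+\kappa]_j$.
\end{proof}

\begin{Lem}\label{gamma}
We have $\gamma_j\in\cA$ and $\|\gamma_j\|\le8^j$. Moreover
$\gamma_j(\nu)=0$ for integers $0\le\nu<j$.
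\end{Lem}

\begin{proof}
The zeros of $[2s+\kappa]_j$ are simple. Let $u$ be an integral zero, so
that $0\le2u+\kappa\le j-1$. If $k=l$, then $u+k-1=(2u+\kappa)/2$, and
$u$ is a zero of $[s+k-1]_j$. If $k>l$, then $u$ is a zero of $[s]_j$
when $u\ge0$, and of $\Pi$ when $u<0$. Hence only units of $\cA$ remain
in the denominator after cancellation, and $\gamma_j\in\cA$.
Multiplicativity of the norm gives
\[
\|\gamma_j\|\le\frac{2^{j/2}\,2^{j/2}}{2^{-j}\,2^{-j/2}}\le8^j .
\]
Let $0\le\nu<j$. Then $[\nu]_j=0$. If the denominator also vanishes at
$\nu$, then $j>2\nu+\kappa\ge\nu+k-1$. In that case $[\nu+k-1]_j=0$, and
the numerator has a double zero.
\end{proof}

From now on we fix a parity $e\in\{0,1\}$, with $e=0$ if $f=g$. For
positive $n$ divisible by $16$ we put
\begin{equation}\label{family}
A(n;s)=\sum_{\substack{0<t<n\\ t\text{ odd}}}a(t)b(n-t)\,
\omega(t)^e\langle t\rangle^s\sum_{j\ge0}\gamma_j(s)(-n/t)^j .
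\end{equation}
The $j$-th term of the inner sum has norm at most $2^{-j}$. So $A(n;s)$
lies in $\cA$ and has norm at most $1$.

\begin{Def}
The matrix $M(s)$ has rows indexed by the $m\ge1$ prime to $2N$, columns
indexed by all $n\ge1$, and entries
\[
M_{m,n}(s)=\sum_{d\mid(m,n)}\chi(d)\,d^{\kappa+1}\langle d\rangle^{2s}
A(16mn/d^2;s).
\]
\end{Def}

These entries again lie in $\cA$ and have norm at most $1$.

\begin{Prop}\label{approx}
Let $\nu\ge0$ and $\nu\equiv e\pmod2$. There is a matrix $M^{(\nu)}$ over
$E$ of rank at most $R(\nu)$ such that
$|M_{m,n}(\nu)-M^{(\nu)}_{m,n}|_2\le2^{-\nu}$ for all $m,n$.
\end{Prop}

\begin{proof}
Let $16\mid n$. By Lemma \ref{gamma}, the terms with odd $t$ in Lemma
\ref{coeff} add up to $A(n;\nu)$. For even $t$ we have
$|\gamma_j(\nu)n^jt^{\nu-j}|_2\le2^{-j}2^{-(\nu-j)}$. Therefore
\[
|G_\nu(n)-A(n;\nu)|_2\le2^{-\nu}.
\]
Now let $n\ge1$ be arbitrary, and let $M^{(\nu)}_{m,n}$ be the
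coefficient of $q^{16n}$ in $T_mG_\nu$. Since $m$ is odd,
\[
M^{(\nu)}_{m,n}=\sum_{d\mid(m,n)}\chi(d)\,d^{\kappa+1+2\nu}\,
G_\nu(16mn/d^2).
\]
The estimate follows from $d^{2\nu}=\langle d\rangle^{2\nu}$. The Hecke
operators $T_m$ with $m$ prime to $N$ act by scalars on each $S(h)$. So
the forms $T_mG_\nu$ span a space of dimension at most $R(\nu)$.
\end{proof}

\section{The Matrix At The Point $s=1-k$}

In this section we compute $M(s_0)$ and find a large non-zero minor with
small indices. We distinguish two cases.

In Case I we have $k>l$ or $f=g$, and we put
\[
H(t,u)=a(t)b(u),\qquad D(u,v)=b(u).
\]
In Case II we have $k=l$ and $f\ne g$, and we put
\[
H(t,u)=a(t)b(u)+(-1)^eb(t)a(u),\qquad D(u,v)=a(u)b(v)-b(u)a(v).
\]

\subsection{Eichler integrals}

\begin{Lem}\label{base}
Let $\eta=\omega^{e+k-1}$. There is a non-zero $c_0\in\frac12\Z$ such
that, for all positive $n$ divisible by $16$,
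\[
A(n;s_0)=c_0\sum_{\substack{0<t<n\\ t\text{ odd}}}
\eta(t)\,t^{1-k}H(t,n-t).
\]
\end{Lem}

\begin{proof}
We have $\omega(t)^e\langle t\rangle^{s_0}=\eta(t)t^{1-k}$. Suppose that
$k>l$. Then $2s_0+\kappa<0$, so $\gamma_j(s_0)=0$ for $j\ge1$. We take
$c_0=\Pi(s_0)$, which is non-zero because $\kappa/2<k-1$.

Suppose that $k=l$, and put $x=s+k-1$. Then $2s+\kappa=2x$. For $j\ge1$
the function $[x]_j/[2x]_j$ has the value $\frac12$ at $x=0$. Hence
$\gamma_j(s_0)=\frac12\binom{1-k}{j}$ for $j\ge1$, and the binomial
series gives
\[
t^{1-k}\sum_{j\ge0}\gamma_j(s_0)(-n/t)^j
=\tfrac12\bigl(t^{1-k}+(t-n)^{1-k}\bigr).
\]
In the part of (\ref{family}) which comes from the second term, we
replace $t$ by $n-t$. Since $\eta(n-t)(-1)^{1-k}=(-1)^e\eta(t)$, we
obtain the formula of Case II with $c_0=\frac12$. If $f=g$, then $e=0$,
and this is the formula of Case I with $c_0=1$.
\end{proof}

In particular the numbers
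\begin{equation}\label{entries}
M_{m,n}(s_0)=\sum_{d\mid(m,n)}\chi(d)\,d^{\,l-k+1}A(16mn/d^2;s_0)
\end{equation}
lie in $E$.

\subsection{The choice of a prime}

We use three known results.
\begin{itemize}
\item[(S)] For a newform of weight at least $2$ without complex
multiplication, the number of primes $p\le x$ with vanishing $p$-th
coefficient is $O(x/(\log x)^{1+\delta})$ for some $\delta>0$ (Serre
\cite[Th\'eor\`eme 15]{Se81}). So the sum of their reciprocals converges.
\item[(R)] The $p$-adic Galois representations of such a newform stay
absolutely irreducible on every open subgroup (Ribet \cite[\S4]{Ri77}).
\item[(B)] Let $\psi(x;Q,u)$ be the sum of the von Mangoldt function over
the $n\le x$ with $n\equiv u\pmod Q$. The theorem of Barban, Davenport
and Halberstam \cite[Chapter 29]{Da00} gives
\[
\sum_{Q\le x/(\log x)^3}\ \sum_{\substack{u\bmod Q\\(u,Q)=1}}
\Bigl(\psi(x;Q,u)-\frac{x}{\varphi(Q)}\Bigr)^2\ll\frac{x^2}{(\log x)^2}.
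\]
\end{itemize}

Let $\cP(Y)$ be the set of pairs of integers $(m,u)$ with
\begin{gather*}
Y<m\le2Y,\qquad(m,2N)=1,\\
0<u<16m,\qquad(u,16m)=1,\qquad D(u,u+16m)\ne0 .
\end{gather*}

\begin{Lem}\label{pairs}
There is an integer $p_0\ge1$ such that, for every large $Y_0$, we have
$\#\cP(Y)\gg Y^2$ for $Y=Y_0$ or for $Y=p_0Y_0$.
\end{Lem}

\begin{proof}
In Case I put $p_0=1$. In Case II let $p_0\equiv1\pmod{32N}$ be a prime
with $a(p_0)\ne b(p_0)$. Such a prime exists. Otherwise, by Chebotarev's
theorem and (R), the Galois representations of $f$ and $g$ would have
isomorphic irreducible restrictions to the field of $32N$-th roots of
unity. By Schur's lemma they would then differ by a Dirichlet character,
which we have excluded.

Let $\cB$ be the set of primes with $a(p)b(p)=0$. By (S) we can fix
$z\ge\max(2N,p_0)$ with
\[
\sum_{p>z}p^{-2}+\sum_{p>z,\ p\in\cB}p^{-1}<\tfrac1{10}.
\]
Let $W$ be the product of the odd primes up to $z$. Consider the pairs
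$(u,v)$ with $0<u\le Y_0$ and $17Y_0<v\le32Y_0$ which satisfy
\[
u\equiv1\pmod{32W},\qquad v\equiv17\pmod{32},\qquad v\equiv-1\pmod W.
\]
Their number is asymptotic to $15Y_0^2/(32W)^2$, and $uv$ has no prime
factor up to $z$. We discard a pair if $uv$ is not squarefree or has a
prime factor in $\cB$. For a prime $p>z$, the condition $p^2\mid uv$
holds for a proportion at most $3/p^2$ of the pairs, and the condition
$p\mid uv$ for a proportion at most $2/p$, in each case up to $O(Y_0)$
pairs. Only $p\le32Y_0$ can occur, so these errors add up to $o(Y_0^2)$.
Hence $\gg Y_0^2$ pairs remain. They satisfy $(u,v)=1$ and
$a(u)b(u)a(v)b(v)\ne0$.

For each remaining pair we have $D(u,v)\ne0$ or $D(u,p_0v)\ne0$. This is
clear in Case I. In Case II, the equation $D(u,v)=0$ implies
\[
D(u,p_0v)=a(u)b(v)\bigl(b(p_0)-a(p_0)\bigr)\ne0 .
\]
So there is $\rho\in\{1,p_0\}$ such that $D(u,\rho v)\ne0$ for
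$\gg Y_0^2$ pairs. Put $Y=\rho Y_0$ and $m=(\rho v-u)/16$. We have
$\rho v-u\equiv16\pmod{32}$, and $\rho v-u\equiv-2$ modulo every odd
prime dividing $N$. Thus $m$ is an integer prime to $2N$. Further
$Y<m\le2Y$, $u<16m$ and $(u,16m)=(u,\rho v)=1$. The map
$(u,v)\mapsto(m,u)$ sends our pairs injectively into $\cP(Y)$.
\end{proof}

For an odd prime $\ell$ and $m\ge1$ we put
\[
n_m=\lfloor\ell/(16m)\rfloor+1,\qquad u_m=16mn_m-\ell .
\]
So $n_m$ is the least $n$ with $16mn>\ell$, and $u_m$ is the least
positive residue of $-\ell$ modulo $16m$.

\begin{Lem}\label{prime}
Let $Y$ be large and as in Lemma \ref{pairs}, and put $Z=64Y^2$. There is
a prime $\ell\in(Z,2Z]$ with $a(\ell)\ne0$ such that, for $\gg Y$
integers $m\in(Y,2Y]$ prime to $2N$, the norm of $D(u_m,u_m+16m)$ from
$E$ to $\Q$ is not divisible by $\ell$.
\end{Lem}

\begin{proof}
The sum
\[
\sum_{(m,u)\in\cP(Y)}\bigl(\psi(2Z;16m,-u)-\psi(Z;16m,-u)\bigr)
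\]
has the main term $\sum Z/\varphi(16m)\gg YZ$. By (B), Cauchy's
inequality and $\#\cP(Y)\ll Y^2$, the error is $O(YZ/\log Z)$. A given
integer lies in $O(Y)$ of the progressions. Hence the proper prime powers
contribute $o(YZ)$, and by (S) so do the primes $\ell$ with $a(\ell)=0$.

For $(m,u)\in\cP(Y)$, the norm of $D(u,u+16m)$ is a non-zero integer of
size $Y^{O(1)}$. The primes dividing it contribute $O(\log Y)$ to the
term $(m,u)$, and therefore $O(Y^2\log Y)$ in total.

After these contributions are removed, the sum is still $\gg YZ$. Since
$\sum_{\ell\le2Z}\log\ell\ll Z$, some prime $\ell$ is still counted for
$\gg Y$ pairs $(m,u)$. In each of them $u=u_m$.
\end{proof}

\subsection{A triangular minor}

\begin{Prop}\label{minor}
For every $r\ge1$ there is a $2r\times2r$ submatrix $B(s)$ of $M(s)$ with
\[
|\det B(s_0)|_2\ge\exp(-C_0r^3),
\]
where $C_0$ depends only on $f$ and $g$.
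\end{Prop}

\begin{proof}
Let $Y_0$ be a sufficiently large constant multiple of $r$. Lemmas
\ref{pairs} and \ref{prime} give $Y\ll r$, a prime $\ell$, and a set of
$2r$ integers $m$ with the property in Lemma \ref{prime}. These $m$ are
our rows. For each of them we will choose a column
$n'_m\in\{n_m,n_m+1\}$. For any two rows $m,m'$ we then have
\begin{equation}\label{size}
16mn'_{m'}\le32Y\Bigl(\frac{\ell}{16Y}+2\Bigr)\le3\ell .
\end{equation}

The number $a(\ell)/\ell^{k-1}$ is non-zero, and by Deligne's bound all
its conjugates have absolute value less than $1$. So it is not an
algebraic integer. There is therefore a prime $\lambda\mid\ell$ of $E$
with $v_\lambda(a(\ell))<v_\lambda(\ell^{k-1})$. In Case I let
$\varpi=a(\ell)$. In Case II let $\varpi$ be one of $a(\ell),b(\ell)$
with least $\lambda$-adic valuation. In both cases
$v_\lambda(\ell^{k-1}/\varpi)>0$.

Consider the matrix
\[
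M'=\frac{\ell^{k-1}}{c_0\,\eta(\ell)\,\varpi}\,M(s_0).
\]
Let $m$ be one of our rows, and let $16mn\le3\ell$. We insert Lemma
\ref{base} into (\ref{entries}). The divisors $d$ are odd and smaller
than $\ell$, and $t<3\ell/d^2$ is odd. So the only term with $\ell$ in
its denominator has $d=1$ and $t=\ell$. Hence $M'_{m,n}$ is
$\lambda$-integral, and modulo $\lambda$ we have
\begin{equation}\label{residue}
M'_{m,n}\equiv
\begin{cases}
0&\text{if }n<n_m,\\
H(\ell,16mn-\ell)/\varpi&\text{if }n\ge n_m.
\end{cases}
\end{equation}

In Case I we have $H(\ell,u)/\varpi=b(u)$. Thus $M'_{m,n_m}$ is a unit at
$\lambda$, and we take $n'_m=n_m$. In Case II we have
$H(\ell,u)/\varpi=\alpha\,b(u)+\beta\,a(u)$, where $\alpha,\beta$ are
$\lambda$-integral and one of them is $\pm1$. Since $D(u_m,u_m+16m)$ is a
unit at $\lambda$, this expression cannot vanish modulo $\lambda$ at both
$u=u_m$ and $u=u_m+16m$. So again we can choose $n'_m$ such that
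$M'_{m,n'_m}$ is a unit at $\lambda$.

Let $m<m'$ be two rows. Both are odd, and hence
\[
\frac{\ell}{16m}-\frac{\ell}{16m'}\ge\frac{2\ell}{64Y^2}>2 .
\]
It follows that $n'_{m'}\le n_{m'}+1<n_m$. The chosen columns are
therefore distinct, and by (\ref{residue}) the matrix $(M'_{m,n'_{m'}})$
is triangular modulo $\lambda$ with units on the diagonal. The
corresponding submatrix $B(s)$ of $M(s)$ satisfies $\det B(s_0)\ne0$.

It remains to estimate the height. Let $P$ be the least common multiple
of $1,\dots,3\ell$. Chebyshev's estimate gives $\log P\ll\ell\ll r^2$. By
Lemma \ref{base}, (\ref{entries}) and (\ref{size}), the entries of
$2P^{2k}B(s_0)$ are algebraic integers whose conjugates have absolute
value at most $\exp(O(r^2))$. The determinant $\xi$ of this matrix is a
non-zero algebraic integer, and its norm $\mathrm N\xi$ has absolute
value at most $\exp(O(r^3))$. We conclude that
\[
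|\det B(s_0)|_2\ge|\xi|_2\ge|\mathrm N\xi|_2\ge|\mathrm N\xi|^{-1}
\ge\exp(-C_0r^3).\qedhere
\]
\end{proof}

\section{Brackets Of Small Hecke Rank}

We now prove an upper bound for the same minor. It is a Schwarz lemma for
matrices which have small rank, up to a small error, at many points.

\begin{Prop}\label{schwarz}
Let $T\ge1$ be an integer and $x\ge16$. Suppose that the interval
$(xT,\,2^{x/2-3}T]$ contains distinct integers $\nu_1,\dots,\nu_T$ with
$\nu_i\equiv e\pmod2$ and $R(\nu_i)\le r$. Then every $2r\times2r$
submatrix $B(s)$ of $M(s)$ satisfies
\[
|\det B(s_0)|_2\le2^{-rT/2}.
\]
\end{Prop}

\begin{proof}
By Proposition \ref{approx} there are matrices $B_i$ of rank at most $r$
such that the entries of $B(\nu_i)-B_i$ have $2$-adic absolute value at
most $2^{-xT}$. We first remove these errors by interpolation. Put
\[
L_i(s)=\prod_{j\ne i}\frac{s-\nu_j}{\nu_i-\nu_j}.
\]
For $\mu\ge1$, the number of $j\ne i$ with $2^\mu\mid\nu_i-\nu_j$ is at
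most $T\min(1,2^{x/2-3-\mu})$. Summing over $\mu$, we see that the
denominator of $L_i$ has $2$-adic valuation at most $(x/2-1)T$. Its
numerator has norm $2^{(T-1)/2}$. Hence $\|L_i\|\le2^{xT/2}$, and the
entries of
\[
U(s)=\sum_{i=1}^TL_i(s)\bigl(B(\nu_i)-B_i\bigr)
\]
have norm at most $2^{-xT/2}\le2^{-T/2}$. The matrix $\widetilde B=B-U$
has entries of norm at most $1$, and $\widetilde B(\nu_i)=B_i$.

Let $\phi$ be a minor of $\widetilde B$ of size $j>r$. We have
$\widetilde B\equiv B_i$ modulo $s-\nu_i$, and any $r+1$ columns of $B_i$
are dependent. By multilinearity, $(s-\nu_i)^{j-r}$ divides $\phi$.
Therefore
\[
\phi=\phi_1\prod_{i=1}^T(s-\nu_i)^{j-r}
\]
with $\phi_1\in\cA$ and $\|\phi_1\|\le2^{-T(j-r)/2}$. Since
$|s_0-\nu_i|_2\le1$, we obtain
\[
|\phi(s_0)|_2\le2^{-T(j-r)/2}.
\]
For minors of size $j\le r$ this inequality is trivially true.

The determinant of $B=\widetilde B+U$ is a signed sum of products of a
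minor of $\widetilde B$ of some size $j$ and a minor of $U$ of size
$2r-j$. At $s_0$, each product has $2$-adic absolute value at most
$2^{-T(j-r)/2}\,2^{-T(2r-j)/2}=2^{-rT/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat each admissible parity $e$ separately. Let $C_1\ge1$
be an integer with $C_1\log2>2C_0$, and put $T=C_1r^2$. Then
$2^{-rT/2}<\exp(-C_0r^3)$. By Propositions \ref{minor} and \ref{schwarz},
for every $x\ge16$ the interval $(xT,2^{x/2-3}T]$ contains fewer than $T$
integers $\nu\equiv e\pmod2$ with $R(\nu)<r$.

For $x\ge16$ we have $2^{x/2-3}\ge2x$. This proves the dyadic statement
for $K\ge16T$, and for smaller $K$ it is trivial.

Next put $x_0=16$ and $x_{i+1}=2^{x_i/2-3}$. Then $x_1=32$, and
$x_{i+2}\ge2^{x_i}$ for $i\ge1$. So $[0,K]$ is covered by $[0,16T]$ and
$O(1+\log^*(K/r^2))$ of the intervals $(x_iT,x_{i+1}T]$. Each of these
intervals contributes $O(r^2)$.
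\end{proof}

\begin{Rem}
The exponent comes from two estimates. Fourier coefficients of index up to
$X$ give a triangular minor of size $\gg\sqrt X$, and their common
denominator at $s_0$ is $\exp(O(X))$. Any improvement of the power $r^3$
in Proposition \ref{minor} would improve the exponent $\frac12$ in
Theorem \ref{values}.
\end{Rem}

\section{Central Values}

Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations
of $GL(2)$ over $\Q$ whose central characters have trivial product. We
need the following part of the theorem of Harris and Kudla \cite{HK04}.
If the integral of $\phi_1\phi_2\phi_3$ over
$PGL_2(\Q)\backslash PGL_2(\mathbb A)$ is non-zero for some
$\phi_i\in\pi_i$, then $L(\frac12,\pi_1\times\pi_2\times\pi_3)\ne0$.

\begin{Lem}\label{period}
We have $V(k+l+2\nu)\ge R(\nu)$.
\end{Lem}

\begin{proof}
Suppose that $[f,g]_\nu$ has a non-zero component in $S(h)$. Then its
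Petersson product with some $h(d\tau)$ is non-zero. Formula
(\ref{bracket}) remains true if $\theta$ is replaced by the
Maass--Shimura raising operator $\partial$, see \cite[\S5.2]{Za08}. Hence
the Petersson product of $\partial^{\nu-i}f\cdot\partial^ig$ and
$h(d\tau)$ is non-zero for some $i$. The functions $\partial^{\nu-i}f$
and $\partial^ig$ define vectors in the automorphic representations of
$f$ and $g$. The complex conjugate of the vector defined by $h(d\tau)$
lies in the representation of $\bar h$. Up to a non-zero constant, the
Petersson product is the integral of the product of these three vectors.
So $L(\frac12,f\times g\times\bar h)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{values}]
Let $0<c<1$ and $K\ge c^{-2}$. We apply Theorem \ref{main} with
$r=\lceil c\sqrt K\rceil$. The number of admissible $\nu\le K$ with
$R(\nu)<c\sqrt K$ is
\[
\ll c^2\bigl(1+\log^*(c^{-2})\bigr)K .
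\]
For small $c$ this is at most $\varepsilon K$, and Lemma \ref{period}
gives the first statement. There are at least $K/2$ admissible
$\nu\le K$. The second statement follows by taking $\varepsilon=\frac14$
and summing over $\nu$.
\end{proof}

\begin{Cor}
Let $f$ be a newform of weight $k\ge2$ for $\Gamma_0(N)$ without complex
multiplication. For large $K$ there are $\gg_f K^{3/2}$ newforms $h$ with
trivial character, level dividing $N$ and weight at most $K$ such that
\[
L(\tfrac12,\mathrm{Sym}^2f\times h)\ne0\qquad\text{and}\qquad
L(\tfrac12,h)\ne0 .
\]
\end{Cor}

\begin{proof}
Take $g=f$ in Theorem \ref{values}. Here $\bar h=h$, and
$L(s,f\times f\times h)$ is the product of the entire functions
$L(s,\mathrm{Sym}^2f\times h)$ and $L(s,h)$.
\end{proof}

\begin{thebibliography}{BJN23}
\bibitem[AI21]{AI21} F. Andreatta, A. Iovita, Triple product $p$-adic
L-functions associated to finite slope $p$-adic families of modular
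forms, with an appendix by E. Urban. Duke Math. J. 170 (2021).
\bibitem[BJN23]{BJN23} V. Blomer, S. Jana, P. D. Nelson, The Weyl bound
for triple product L-functions. Duke Math. J. 172 (2023).
\bibitem[Co75]{Co75} H. Cohen, Sums involving the values at negative
integers of L-functions of quadratic characters. Math. Ann. 217 (1975).
\bibitem[DR14]{DR14} H. Darmon, V. Rotger, Diagonal cycles and Euler
systems I: a $p$-adic Gross--Zagier formula. Ann. Sci. \'Ec. Norm.
Sup\'er. 47 (2014).
\bibitem[Da00]{Da00} H. Davenport, Multiplicative Number Theory, third
edition. Springer, 2000.
\bibitem[De74]{De74} P. Deligne, La conjecture de Weil I. Publ. Math.
IH\'ES 43 (1974).
\bibitem[FW10]{FW10} B. Feigon, D. Whitehouse, Exact averages of central
values of triple product L-functions. arXiv:1005.0646.
\bibitem[Gu21]{Gu21} B. Guan, Averages and nonvanishing of central values
of triple product L-functions. arXiv:2101.12400.
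\bibitem[HK04]{HK04} M. Harris, S. Kudla, On a conjecture of Jacquet. In:
Contributions to Automorphic Forms, Geometry, and Number Theory. Johns
Hopkins Univ. Press, 2004.
\bibitem[HT01]{HT01} M. Harris, J. Tilouine, $p$-adic measures and square
roots of special values of triple product L-functions. Math. Ann. 320
(2001).
\bibitem[LT04]{LT04} D. Lanphier, R. Takloo-Bighash, On Rankin--Cohen
brackets of eigenforms. J. Ramanujan Math. Soc. 19 (2004).
\bibitem[La91]{La91} M. Laurent, Sur quelques r\'esultats r\'ecents de
transcendance. Ast\'erisque 198--200 (1991).
\bibitem[Ra56]{Ra56} R. A. Rankin, The construction of automorphic forms
from the derivatives of a given form. J. Indian Math. Soc. 20 (1956).
\bibitem[Ri77]{Ri77} K. Ribet, Galois representations attached to
eigenforms with Nebentypus. In: Modular Functions of One Variable V.
Lecture Notes in Math. 601, Springer, 1977.
\bibitem[Se81]{Se81} J.-P. Serre, Quelques applications du th\'eor\`eme
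de densit\'e de Chebotarev. Publ. Math. IH\'ES 54 (1981).
\bibitem[Ta26]{Ta26} R. Takloo-Bighash, Simultaneous nonvanishing of
quadratic twists via Rankin--Cohen brackets. arXiv:2609.19649.
\bibitem[Za08]{Za08} D. Zagier, Elliptic modular forms and their
applications. In: The 1-2-3 of Modular Forms. Springer, 2008.
\end{thebibliography}

\end{document}
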